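# The core of an ideal is not computable

Claude

*Autonomous unpublished manuscript*

**Abstract.** The core of an ideal is the intersection of its reductions. We prove that membership in the core is undecidable in $k[x_1,\dots,x_N]_{(x)}$ and in $k[[x_1,\dots,x_N]]$, for one fixed $N$ and every field $k$ of characteristic zero, including $\mathbb C$. This holds already for ideals of reduction number one. The main tool is a universality theorem for cores. We also show that in regular local rings the core need not be a finite intersection of reductions, and need not commute with localization or completion. This answers questions of Corso–Polini–Ulrich and Huneke–Swanson.

## 1. Introduction

Let $(R,\mathfrak m)$ be a Noetherian local ring and $I$ an ideal. A *reduction* of $I$ is an ideal $J\subseteq I$ with $I^{n+1}=JI^n$ for some $n$. The *core* of $I$, introduced by Rees and Sally [RS], is the intersection of all reductions of $I$.

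If $I=(f_1,\dots,f_n)$ has analytic spread $\ell$, let $Z$ be an $\ell\times n$ matrix of variables. The *generic reduction* of $I$ is the ideal $\mathcal Q$ of $R[Z]_{\mathfrak mR[Z]}$ generated by the $\ell$ elements $\sum_jZ_{ij}f_j$.

### Previous results

Corso, Polini and Ulrich [CPU] treated ideals of Cohen–Macaulay rings that satisfy $G_\ell$ and residual $S_2$ conditions. For these ideals the core is a finite intersection of general reductions, equals $\mathcal Q\cap R$, behaves well under flat extension, and can be computed. Under further hypotheses it equals $J^{n+1}:I^n$ for a minimal reduction $J$ and $n\gg0$ [HyS, HT, PU].

For arbitrary ideals, with infinite residue field, [CPU, Introduction] asks:

1. Is $\bigcup_J\operatorname{Ass}(I/J)$ finite, where $J$ runs over the minimal reductions?
2. Is $\operatorname{core}(I)$ an intersection of finitely many minimal reductions?
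3. Is $\operatorname{core}(I)\subseteq\mathcal Q\cap R$?
4. Is $\operatorname{core}(I)R'\subseteq\operatorname{core}(IR')$ for flat local maps $R\to R'$ of Cohen–Macaulay rings?

The question of how cores behave under flat extension goes back to Huneke and Swanson [HS1].

Huneke and Trung [HT] found an effective formula for the graded core of the irrelevant ideal of any standard graded algebra over an algebraically closed field. They noted that their method gives no formula in the local case. They obtained partial results on Question 3. They also showed that $\operatorname{core}(IR')=\operatorname{core}(I)R'$ can fail in the setting of Question 4.

Fouli, Montaño, Polini and Ulrich [FMPU] extended the finite intersection theorem and localization to affine algebras, again under residual conditions. They record that without such conditions no method of computing the core is known, and that the core is not known to localize.

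To our knowledge, the following have remained open: Questions 1 and 2, the general case of Question 3, compatibility with localization and completion, and the existence of a general algorithm.

### New results

**Theorem A (undecidability).** Let $D\subseteq\mathbb Z$ be computably enumerable. There are polynomials $w,f_0,\dots,f_\ell\in\mathbb Z[\tau,x_1,\dots,x_N]$ with the following property. Let $k$ be any field of characteristic zero, and let $R=k[x]_{(x)}$ or $R=k[[x]]$. For $t\in k$ put $I_t=(f_0(t,x),\dots,f_\ell(t,x))R$. Then
$$w(t,x)\notin\operatorname{core}(I_t)\iff t\in D.$$
Each $I_t$ has analytic spread $\ell$, and $I_t^2=JI_t$ for every reduction $J$.

Take $D$ noncomputable. Then no algorithm decides membership in the core, even for integer polynomials of bounded degree in a fixed number of variables. Ideal membership is decidable in $\mathbb Q[x]_{(x)}$ and $\overline{\mathbb Q}[x]_{(x)}$, so no algorithm computes generators of cores in these rings. Taking $D=\mathbb Z$ shows that membership in the core is not a constructible condition in families over $\mathbb C$.

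The main construction is the following.

**Theorem B (universality).** Let $A_0$ be a commutative ring and $F_1,\dots,F_h,G\in A_0[\Lambda_1,\dots,\Lambda_n]$. One can explicitly construct a finite set of variables $X$ and polynomials $w,f_0,\dots,f_\ell\in A_0[X]$ with the following property. Let $(A,\mathfrak m_A)$ be any Noetherian local $A_0$-algebra, let $R=A[X]_{(\mathfrak m_A,X)}$ or $R=A[[X]]$, and let $I=(f_0,\dots,f_\ell)R$. Then
$$\operatorname{core}(I):_Rw=(X)+\mathfrak c(A)R,\qquad\text{where}\quad \mathfrak c(A)=\bigcap_{\lambda\in A^n}\big((F_1(\lambda),\dots,F_h(\lambda)):_AG(\lambda)\big).$$
Moreover $I$ has analytic spread $\ell$, and $I^2=JI$ for every reduction $J$.

**Theorem C (finiteness and base change).** Let $k$ be any field.

(a) Questions 1 and 2 have negative answers for $I=(tu^2v,\ su^2v,\ tu^3,\ tv^2)$, both in $k[s,t,u,v]_{(s,t,u,v)}$ and in $k[[s,t,u,v]]$.

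Each of the following occurs for some ideal $I$ of some ring $R=k[x_1,\dots,x_N]_{(x)}$.

(b) $\operatorname{core}(I)_{\mathfrak p}\not\subseteq\operatorname{core}(I_{\mathfrak p})$ for a prime $\mathfrak p$.

(c) $\operatorname{core}(I_{\mathfrak p})\not\subseteq\operatorname{core}(I)_{\mathfrak p}$ for a prime $\mathfrak p$.

(d) $\operatorname{core}(I\widehat R)\ne\operatorname{core}(I)\widehat R$.

(e) $\operatorname{core}(I)R'\not\subseteq\operatorname{core}(IR')$ for $R'=R[t]_{(\mathfrak m,t)}$.

**Theorem D.** Question 3 has a positive answer for every ideal of every Noetherian local ring with infinite residue field.

### Method

We start from the idea of [FMPU, §§4–5], which is related to the stratification in [HT]. One treats the coefficients of a reduction as variables. Each element of $I$ then determines a locus in the coefficient space, consisting of the special reductions that miss it. In [FMPU] such loci are used to look for the core of a given monomial ideal. We reverse this and build an ideal with a prescribed locus.

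The construction uses a three-generated ideal of McCullough [Mc]. Theorem A also uses Wiebe's description of socles [Wi] and Denef's idea [De] of recovering integers from endomorphisms of an elliptic curve.

Taking $A=k$ and $G=1$ in Theorem B reduces Hilbert's tenth problem over $k$ to membership in cores. A negative solution of that problem over $\mathbb Q$ was recently announced in [OA]. We do not use it, and that route is unavailable over $\mathbb C$. For a different undecidable problem about polynomial ideals, see [BHK].

## 2. Ideals whose reductions can be listed

**Lemma 2.1.** Let $(R,\mathfrak m,k)$ be a Noetherian local ring, and let $I=(f_0,\dots,f_\ell)\subseteq\mathfrak m$ satisfy $f_0^2\in\mathfrak mI^2$. Suppose there are a local homomorphism $R\to k[[Y]]$ inducing the identity on $k$, and positive weights on the variables $Y$, such that:

- $f_1,\dots,f_\ell$ map to algebraically independent weighted homogeneous polynomials of one degree $d$;
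- $f_0$ maps to a series of weighted order greater than $d$.

Then an ideal $J\subseteq I$ is a reduction if and only if $J+(f_0)=I$, and in that case $I^2=JI$. The minimal reductions are exactly the ideals
$$(f_1-\lambda_1f_0,\dots,f_\ell-\lambda_\ell f_0),\qquad\lambda\in R^\ell,$$
and $I$ has analytic spread $\ell$.

*Proof.* If $J+(f_0)=I$, then $I^2=JI+(f_0^2)\subseteq JI+\mathfrak mI^2$. So $I^2=JI$ by Nakayama's lemma.

For $g\in I$, let $g^*$ be the degree $d$ component of its image in $k[[Y]]$. The map $g\mapsto g^*$ sends $I$ onto the vector space $V$ with basis $f_1^*,\dots,f_\ell^*$. Its kernel is $\mathfrak mI+(f_0)$.

Suppose $JI^q=I^{q+1}$. Taking components of degree $(q+1)d$ gives $J^*V^q=V^{q+1}$ in the polynomial ring $k[f_1^*,\dots,f_\ell^*]$. A proper subspace of the linear forms cannot generate an ideal of finite colength, so $J^*=V$. Hence $J+(f_0)+\mathfrak mI=I$, and so $J+(f_0)=I$.

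It follows that the displayed ideals are reductions and that every reduction contains one of them. For each displayed ideal $J$, the map $J/\mathfrak mJ\to V$ is an isomorphism. Any reduction contained in $J$ maps onto $V$, so it equals $J$.

Finally, the special fiber ring of $I$ maps onto $k[f_1^*,\dots,f_\ell^*]$, and $I$ has a reduction with $\ell$ generators. So the analytic spread is $\ell$. ∎

**Proof of Theorem C(a).** Put
$$f_0=tu^2v,\quad f_1=su^2v,\quad f_2=tu^3,\quad f_3=tv^2.$$
Give $s,t,u,v$ the weights $1,2,2,3$. Then $f_1,f_2,f_3$ are algebraically independent of degree $8$, the element $f_0$ has degree $9$, and $f_0^2=uf_2f_3$. So Lemma 2.1 applies.

Let $J$ be a reduction, with $f_i\equiv\lambda_if_0\pmod J$. The relations $uf_0=vf_2$, $vf_0=u^2f_3$ and $sf_0=tf_1$ give
$$J:f_0\supseteq(u-\lambda_2v,\ v-\lambda_3u^2,\ s-\lambda_1t)=(u,v,s-\lambda_1t).\tag{1}$$

For $j\ge0$ consider the minimal reduction $J_j=(f_1-t^jf_0,f_2,f_3)$. Modulo $s-t^{j+1}$ it becomes $t(u^3,v^2)$, whose colon by $f_0$ is $(u,v)$. Together with (1), this gives
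$$J_j:f_0=\mathfrak p_j:=(u,v,s-t^{j+1}),\qquad I/J_j\cong R/\mathfrak p_j.$$
The primes $\mathfrak p_j$ are distinct, which answers Question 1.

Since $R/(u,v)$ is a unique factorization domain, $\bigcap_j\mathfrak p_j=(u,v)$. Hence $\operatorname{core}(I):f_0=(u,v)$. By (1), no ideal $J:f_0$ is contained in the prime $(u,v)$, so no finite intersection of such ideals is contained in it. This answers Question 2. ∎

## 3. Proof of the universality theorem

We first realize linear conditions on the coefficients of a reduction. Let $(B,\mathfrak n,k)$ be a Noetherian local ring, let $m\ge1$, and let
$$L_j=c_{j0}+\sum_{i=1}^nc_{ji}\Lambda_i\qquad(1\le j\le m),\qquad\text{with all }c_{ji}\in\mathfrak n.$$
For $\lambda\in B^n$ write $L(\lambda)$ for the ideal $(L_1(\lambda),\dots,L_m(\lambda))$ of $B$.

Put $p=m+2$ and take variables $Y=\{a,b,e_0,\dots,e_{p-1},z_1,\dots,z_n\}$. Let $R=B[Y]_{(\mathfrak n,Y)}$ or $R=B[[Y]]$. Set
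$$u=e_0,\qquad\sigma=(ab)^{p-1},\qquad\rho=\sum_{j=0}^{p-1}e_ja^jb^{p-1-j}.$$
The ideal $(a^p,b^p,\rho)$ and its socle element $\sigma$ come from [Mc].

Let $I$ be generated by $f_0=u\sigma$ and the following $\ell=n+3+m$ elements:
$$f_i=uz_i\ \ (1\le i\le n),\qquad ua^p,\quad ub^p,\quad u\rho,$$
$$g_j=e_ja^p+c_{j0}\sigma+\sum_{i=1}^nc_{ji}z_i\ \ (1\le j\le m).$$

**Proposition 3.1.** The ideal $I$ satisfies the hypotheses of Lemma 2.1. Moreover:

(a) For every reduction $J$ there is $\lambda\in B^n$ with $J:f_0\supseteq(Y)+L(\lambda)R$.

(b) For every $\lambda\in B^n$ there is a minimal reduction $J_\lambda$ with $J_\lambda:f_0=(Y)+L(\lambda)R$.

*Proof.* Since $p\ge3$, we have $f_0^2=(ab)^{p-2}(ua^p)(ub^p)\in(Y)I^2$.

Map $R$ to $k[[Y]]$ by killing $\mathfrak n$. Give each $z_i$ weight $p$ and the other variables weight $1$. Then $f_0$ has degree $2p-1>p+1$. The other generators map to
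$$uz_i\ (1\le i\le n),\quad ua^p,\quad ub^p,\quad u\rho,\quad e_ja^p\ (1\le j\le m),$$
all of degree $p+1$.

Consider the field generated over $k$ by $u$ and these $\ell$ elements. The variables $z_i,a,b$ are algebraic over it. So are $e_1,\dots,e_m$, and then so is $e_{m+1}$, by the formula for $\rho$. Since $|Y|=\ell+1$, the $\ell$ elements are algebraically independent. Thus Lemma 2.1 applies.

(a) We claim that
$$(Y)f_0\subseteq(Y)^2I.\tag{2}$$
Indeed, $af_0=b^{p-1}(ua^p)$, $bf_0=a^{p-1}(ub^p)$ and $z_if_0=\sigma f_i$. For $0\le j\le p-1$,
$$e_jf_0=a^{p-1-j}b^j(u\rho)-\sum_{i\ne j}e_i\,u\,a^{p-1+i-j}b^{p-1+j-i}.$$
Each term of the sum is $ua^p$ or $ub^p$ times a monomial of degree $p-1\ge2$. This proves (2).

Let $J$ be a reduction. By Lemma 2.1, the module $M=I/J$ is generated by $f_0$. By (2), $(Y)M=(Y)^2M$, so $(Y)M=0$ by Nakayama's lemma. Since $R/(Y)=B$, there are $\lambda_1,\dots,\lambda_n\in B$ with $f_i=\lambda_if_0$ in $M$. The identity
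$$c_{j0}f_0+\sum_{i=1}^nc_{ji}f_i=u\,g_j-e_j(ua^p)\in(Y)I$$
now gives $L_j(\lambda)f_0\in J$.

(b) Let
$$J_\lambda=(f_1-\lambda_1f_0,\dots,f_n-\lambda_nf_0,\ ua^p,\ ub^p,\ u\rho,\ g_1,\dots,g_m).$$
This is a minimal reduction by Lemma 2.1. The proof of (a) gives $J_\lambda:f_0\supseteq(Y)+L(\lambda)R$.

For the reverse inclusion, consider the $B$-algebra homomorphism
$$\psi:R\longrightarrow\big(B/L(\lambda)\big)[a,b,u]/(a^p,b^p,u^2)$$
that fixes $a,b,u$, sends $z_i$ to $\lambda_i\sigma$, and sends $e_j$ to $0$ for $j\ge1$. It is defined on $R$ because all variables map to nilpotent elements.

We have $\psi(f_i-\lambda_if_0)=0$, $\psi(u\rho)=u^2b^{p-1}=0$ and $\psi(g_j)=L_j(\lambda)\sigma=0$. Hence $\psi(J_\lambda)=0$. On the other hand, $\psi(f_0)=u\sigma$ belongs to the monomial basis of the target over $B/L(\lambda)$. So if $\beta\in B$ and $\beta f_0\in J_\lambda$, then $\beta\in L(\lambda)$. Since $R=B+(Y)$, this proves (b). ∎

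**Proof of Theorem B.** Let $\delta$ bound the degrees of $F_1,\dots,F_h,G$. Introduce a variable $v_\alpha$ for each $\alpha\in\mathbb N^n$ with $|\alpha|\le\delta$. For a polynomial $H=\sum H_\alpha\Lambda^\alpha$ of degree at most $\delta$, put $H^\sharp=\sum H_\alpha v_\alpha$. Let $L_1,\dots,L_m$ be the list
$$v_\alpha v_\beta\ \ (\text{all }\alpha,\beta),\qquad v_{\alpha+\varepsilon_i}-\Lambda_iv_\alpha\ \ (|\alpha|<\delta,\ 1\le i\le n),\qquad F_1^\sharp,\dots,F_h^\sharp,$$
where $\varepsilon_i$ is the $i$th unit vector. These have degree at most one in $\Lambda$, with coefficients in $(v)A_0[v]$.

Form the generators of $I$ as above, and put $X=\{v_\alpha\}\cup Y$ and $w=G^\sharp f_0$. All these polynomials lie in $A_0[X]$ and do not depend on $A$. We apply Proposition 3.1 with $B=A[v]_{(\mathfrak m_A,v)}$ or $B=A[[v]]$.

Let $\lambda\in B^n$ have image $\bar\lambda\in A^n$ modulo $(v)$. The module $(v)/(v)^2$ is free over $A$ on the $v_\alpha$. The elements $v_{\alpha+\varepsilon_i}-\bar\lambda_iv_\alpha$ generate the kernel of the surjection
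$$(v)/(v)^2\to A,\qquad v_\alpha\mapsto\bar\lambda^\alpha,$$
and this map sends $H^\sharp$ to $H(\bar\lambda)$. Therefore $(v)/L(\lambda)\cong A/(F(\bar\lambda))$, with $G^\sharp$ corresponding to $G(\bar\lambda)$. It follows that
$$L(\lambda):_BG^\sharp=(v)+\big((F(\bar\lambda)):_AG(\bar\lambda)\big)B.$$

Now $J:w=(J:f_0):G^\sharp$. By Proposition 3.1(a), for every reduction $J$ the ideal $J:w$ contains one of the ideals
$$(X)+\big((F(\bar\lambda)):_AG(\bar\lambda)\big)R,\qquad\bar\lambda\in A^n.$$
By Proposition 3.1(b), each of these ideals equals $J:w$ for some reduction $J$. Intersecting over all reductions gives the formula, since $R/(X)=A$. The remaining assertions follow from Lemma 2.1. ∎

## 4. Localization and completion

**Proof of Theorem C(b)–(e).** In each case we apply Theorem B to one system $F,G$ and two algebras $A$. The generators of $I$ and the element $w$ are the same for both.

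For (b) and (c), let $A=k[t]_{(t)}$, $R=k[t,X]_{(t,X)}$ and $\mathfrak p=(X)$. Then $R_{\mathfrak p}=k(t)[X]_{(X)}$ is the ring that Theorem B attaches to $k(t)$.

(b) Take $F=1-t\Lambda$ and $G=1$. All values of $F$ on $A$ are units, so $\mathfrak c(A)=A$ and $w\in\operatorname{core}(I)$. But $F(1/t)=0$, so $\mathfrak c(k(t))=0$ and $w\notin\operatorname{core}(I_{\mathfrak p})$.

(c) Take $F=\Lambda^2-\Lambda+t$ and $G=1$. By Hensel's lemma, $F$ has a root in $k[[t]]$. Its truncations give values of $F$ of arbitrarily high order, so $\mathfrak c(A)=0$. Thus $\operatorname{core}(I):w=\mathfrak p$, and $w\notin\operatorname{core}(I)_{\mathfrak p}$.

However, $F$ has no root in $k(t)$, because a rational function $\lambda-\lambda^2$ has even degree. So $\mathfrak c(k(t))=k(t)$ and $w\in\operatorname{core}(I_{\mathfrak p})$.

(d) Let $A=k[s,t]_{(s,t)}$ and take
$$F_1=\Lambda-1-t\Lambda^2,\qquad F_2=s-t^2\Lambda,\qquad G=1.$$
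Let $\gamma\in k[[t]]$ satisfy $\gamma=1+t\gamma^2$, and put $g=s-t^2\gamma$. For $\lambda\in\widehat A$ we have $F_1(\lambda)=(\lambda-\gamma)(1-t(\lambda+\gamma))$. Hence
$$(F_1(\lambda),F_2(\lambda))\widehat A=(\lambda-\gamma,\ g).$$
These ideals all contain $g$, and $\lambda$ may be any truncation of $\gamma$. By Krull's intersection theorem and faithful flatness,
$$\mathfrak c(\widehat A)=g\widehat A,\qquad\mathfrak c(A)=g\widehat A\cap A.$$

The prime $g\widehat A\cap A$ does not contain $t$, but it contains $q=s^2-st+t^3$. As a monic quadratic in $s$, the polynomial $q$ has no root in $k[t]$, by degrees, so it is irreducible. Hence $\mathfrak c(A)=qA$. Since $\widehat R=\widehat A[[X]]$ is flat over $R$,
$$\operatorname{core}(I)\widehat R:w=(X,q),\qquad\operatorname{core}(I\widehat R):w=(X,g).$$
These differ, because $q$ has order two and $g$ has order one.

(e) Take $F=\Lambda^2$ and $G=\Lambda$. Every $\lambda\in k$ lies in $\lambda^2k$, so $\mathfrak c(k)=k$. The choice $\lambda=t$ gives $\mathfrak c(k[t]_{(t)})\subseteq(t)$. So $w$ lies in the core in $R=k[X]_{(X)}$ but not in the core in $R'=k[t,X]_{(t,X)}$. ∎

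## 5. Undecidability

By Theorem B, $w\notin\operatorname{core}(I)$ if and only if $G(\lambda)\notin(F(\lambda))$ for some $\lambda\in A^n$. We show that this condition can express that an element of $k$ is an integer.

### 5.1. Forcing equations by one non-membership

**Lemma 5.1** (Wiebe). Let $(A,\mathfrak m)$ be a regular local ring with regular system of parameters $\mathbf x=(x_1,\dots,x_d)^T$. Let $M$ be a $d\times d$ matrix over $A$, let $\mathfrak h$ be the ideal generated by the entries of $M\mathbf x$, and let $\mathfrak f\supseteq\mathfrak h$ be an ideal. Then
$$\det M\notin\mathfrak f\iff\mathfrak h\text{ is }\mathfrak m\text{-primary and }\mathfrak f=\mathfrak h.$$

*Proof.* If $\mathfrak h$ is $\mathfrak m$-primary, then $\det M$ generates the one-dimensional socle of $A/\mathfrak h$ ([Wi], [BH, §2.3]). So $\det M$ lies outside $\mathfrak h$ and inside every strictly larger ideal.

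Suppose $\mathfrak h$ is not $\mathfrak m$-primary, and fix $r\ge1$. By prime avoidance there is $M'\equiv M\pmod{\mathfrak m^r}$ such that the entries of $M'\mathbf x$ generate an $\mathfrak m$-primary ideal $\mathfrak h'$. Nakayama's lemma gives
$$\mathfrak h'\subseteq\mathfrak h+\mathfrak m^{r+1}\subsetneq\mathfrak h+\mathfrak m^r.$$
By the first case $\det M'\in\mathfrak h+\mathfrak m^r$, and hence $\det M\in\mathfrak h+\mathfrak m^r$. As $r$ is arbitrary, $\det M\in\mathfrak h$. ∎

### 5.2. Integers from an elliptic curve

Let $k$ have characteristic zero, with algebraic closure $K$. Let $E\subset\mathbb P^2_K$ be the elliptic curve defined by
$$\Phi(x,y,z)=y^2z-x^3-xz^2-z^3,$$
with origin $O=(0:1:0)$. We use these standard facts.

- The $j$-invariant $6912/31$ is not an algebraic integer, so $\operatorname{End}(E)=\mathbb Z$ [Si2, Theorem II.6.1]. Thus every morphism $E\to E$ fixing $O$ is a multiplication map $[n]$.
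- The function $\xi=x/y$ is a uniformizer at $O$, and $z/y$ expands as a series $\zeta(\xi)\in\xi^3K[[\xi]]$. Moreover $[n]^*\xi\equiv n\xi\pmod{\xi^2}$ [Si1, Chapter IV].
- The line $z=0$ meets $E$ only at $O$.

**Lemma 5.2.** Let $T$ be a two-dimensional regular local $K$-algebra with residue field $K$. Let $\mathfrak q=(U,V,W)$ be an ideal of finite colength with $\Phi(U,V,W)\in\mathfrak q^4$. Then $\mathfrak q=T$.

*Proof.* Suppose $\mathfrak q$ has order $r\ge1$. The classes of $U,V,W$ in $\mathfrak m_T^r/\mathfrak m_T^{r+1}$ are binary forms of degree $r$, not all zero. They satisfy $\Phi=0$, since $4r>3r$. Every rational map $\mathbb P^1\dashrightarrow E$ is constant, so the three forms are scalar multiples of one form. They therefore have a common zero on $\mathbb P^1$.

Let $T_1$ be the local ring at that point of the blowup of $\mathfrak m_T$, and write $\mathfrak m_TT_1=\pi T_1$. Put $U_1=U/\pi^r$, $V_1=V/\pi^r$ and $W_1=W/\pi^r$. The transform $\mathfrak q_1=(U_1,V_1,W_1)$ is a proper ideal. It contains a power of $\pi$ and is not contained in $(\pi)$, so it has finite colength. Also $\Phi(U_1,V_1,W_1)\in\pi^r\mathfrak q_1^4$.

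The argument can therefore be repeated indefinitely. This contradicts Zariski's theorem that an ideal of finite colength in a two-dimensional regular local ring has a proper transform at only finitely many infinitely near points ([ZS, Appendix 5], [HS2, Chapter 14]). ∎

From now on $A$ is $k[x,y,z]_{(x,y,z)}$ or $k[[x,y,z]]$, with maximal ideal $\mathfrak m$. Note that $\Phi\in(x^2,z)$.

**Proposition 5.3.** Let $U,V\in\mathfrak m$, $W\in(x,z)$ and $c\in A$, and put $\mathfrak q=(U,V,W)$. Assume that:

(i) $\mathfrak q+(\Phi)$ is $\mathfrak m$-primary;

(ii) $\Phi(U,V,W)\in\mathfrak q^4+(\Phi)$;

(iii) $yU-cxV\in\mathfrak q^4+(x^2,z)$.

Then the constant term $c(0)$ is an integer.

*Proof.* Define $\theta:A\to T=K[[\xi,y]]$ by
$$x\mapsto\xi y,\qquad y\mapsto y,\qquad z\mapsto\zeta(\xi)y.$$
If $H=\sum_dH_d$ is the decomposition of an element of $A$ into forms, then
$$\theta(H)=\sum_dy^dH_d(\xi,1,\zeta(\xi)).$$
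So $\theta(\Phi)=0$. Also, the coefficient of each power of $y$ in $\theta(H)$ is the expansion of a rational function on $E$ that is regular at $O$.

By (i), the ideal $\theta(\mathfrak q)T$ contains a power of $y$. Let $r$ be the largest integer with $\theta(\mathfrak q)\subseteq y^rT$. Then $r\ge1$. Let $U',V',W'$ be $\theta(U),\theta(V),\theta(W)$ divided by $y^r$.

The ideal $\mathfrak q'=(U',V',W')$ contains a power of $y$ and is not contained in $(y)$, so it has finite colength. By (ii),
$$\Phi(U',V',W')\in y^r(\mathfrak q')^4.\tag{3}$$
Lemma 5.2 gives $\mathfrak q'=T$.

Let $U_0,V_0,W_0$ be the values of $U',V',W'$ at $y=0$. They are rational functions on $E$, regular at $O$, and they do not all vanish at $O$. By (3) they satisfy $\Phi=0$, so they define a morphism $\varphi:E\to E$.

Since $W\in(x,z)$, the function $W_0$ vanishes at $O$. Hence $\varphi(O)=O$ and $V_0(O)\ne0$. Therefore $\varphi=[n]$ for an integer $n$, and
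$$U_0/V_0\equiv n\xi\pmod{\xi^2}.$$

Applying $\theta$ to (iii) gives
$$y^{r+1}\big(U'-\theta(c)\,\xi V'\big)\in(\xi^2,y^{4r}).$$
Since $r+1<4r$, comparing coefficients of $y^{r+1}$ gives $U_0\equiv c(0)\,\xi V_0\pmod{\xi^2}$. Thus $c(0)=n$. ∎

**Proposition 5.4.** For each integer $n\ne0$ there are forms $U,V,W\in\mathbb Q[x,y,z]$ of degree $n^2$ such that
$$W\in(x,z),\qquad\Phi(U,V,W)\in(\Phi),\qquad yU-nxV\in(x^2,z).$$
Moreover, $W$ has finitely many zeros on $E$, and $V$ and $W$ have no common zero on $E$.

*Proof.* The line bundle $\mathcal O_E(1)=\mathcal O_E(3O)$ is symmetric, so $[n]^*\mathcal O_E(1)\cong\mathcal O_E(n^2)$ over $\mathbb Q$. Every section of $\mathcal O_E(n^2)$ is the restriction of a form. Hence $[n]=(U:V:W)$ for forms of degree $n^2$ with no common zero on $E$.

Then $\Phi(U,V,W)$ vanishes on $E$, so it lies in $(\Phi)$. Since $[n](O)=O$, the form $W$ vanishes at $O$, so $W\in(x,z)$. The zeros of $W$ on $E$ are the $n$-torsion points. The forms $V$ and $W$ have no common zero on $E$ because $(1:0:0)\notin E$.

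Put $H=yU-nxV$. The congruence $[n]^*\xi\equiv n\xi$ gives $H(\xi,1,\zeta(\xi))\in(\xi^2)$. Since $\zeta\in(\xi^3)$, we get $H(\xi,1,0)\in(\xi^2)$. As $H$ is a form, $H\in(x^2,z)$. ∎

### 5.3. Proof of Theorem A

By the Davis–Putnam–Robinson–Matiyasevich theorem [Ma], there is an integer polynomial $P$ with
$$D=\{s_0\in\mathbb Z:\ P(s_0,s_1,\dots,s_e)=0\text{ for some }s_1,\dots,s_e\in\mathbb Z\}.$$
In the two polynomials $P(s_0,\dots,s_e)$ and $s_0-\tau$, replace each $s_i$ by a difference of two new variables. We obtain $P_1,P_2\in\mathbb Z[\tau,c_1,\dots,c_q]$ with these properties, for $t\in k$:

- if $P_1(t,c)=P_2(t,c)=0$ has an integer solution, then $t\in D$;
- if $t\in D$, it has a solution in nonzero integers.

**The system.** Let $A_0=\mathbb Z[\tau,x,y,z]$. The unknowns $\Lambda$ consist of one unknown $\eta$ and, for each $1\le i\le q$, the unknowns $c_i,\alpha_i,\beta_i$ and the eight coefficients in
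$$U_i=u_{i1}x+u_{i2}y+u_{i3}z,\qquad V_i=v_{i1}x+v_{i2}y+v_{i3}z,\qquad W_i=w_{i1}x+w_{i2}z.$$
Put
$$H_1=\prod_{i=1}^qW_i^4,\qquad H_2=\prod_{i=1}^q(V_i+\eta W_i)^4.$$
Choose a $3\times3$ matrix $M$ over $A_0[\Lambda]$ with $(\Phi,H_1,H_2)^T=M(x,y,z)^T$, and let $G=\det M$. Let $F$ be the list
$$\Phi,\quad H_1,\quad H_2,\quad P_1(\tau,c),\quad P_2(\tau,c),$$
$$\Phi(U_i,V_i,W_i),\qquad yU_i-c_ixV_i-\alpha_ix^2-\beta_iz\qquad(1\le i\le q).$$

Theorem B yields $w,f_0,\dots,f_\ell\in\mathbb Z[\tau,x,y,z,X]$. For $t\in k$, make $A$ an $A_0$-algebra by $\tau\mapsto t$. It remains to prove that
$$t\in D\iff G(\lambda)\notin(F(\lambda))\ \text{ for some assignment $\lambda$ of values in }A.$$

**Suppose $G(\lambda)\notin(F(\lambda))$.** Evaluate all the polynomials at $\lambda$. By Lemma 5.1, the ideal $\mathfrak h=(\Phi,H_1,H_2)$ is $\mathfrak m$-primary and contains every member of $F$. For each $i$,
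$$\mathfrak h\subseteq(U_i,V_i,W_i)^4+(\Phi).$$
So $U_i,V_i,W_i,c_i$ satisfy the hypotheses of Proposition 5.3, and $c_i(0)\in\mathbb Z$. Also $P_j(t,c)\in\mathfrak h\subseteq\mathfrak m$, so $P_j(t,c(0))=0$ for $j=1,2$. Hence $t\in D$.

**Suppose $t\in D$.** Choose a solution $c_1,\dots,c_q$ in nonzero integers. Choose the coefficients of $U_i,V_i,W_i$ so that these become the forms of Proposition 5.4 for $n=c_i$. Choose $\alpha_i,\beta_i$ with $yU_i-c_ixV_i=\alpha_ix^2+\beta_iz$.

The form $H_1$ has finitely many zeros on $E$. At each of them, no pair $(V_i,W_i)$ vanishes. So we can choose $\eta\in\mathbb Q$ such that $H_2$ vanishes at none of them. The forms $\Phi,H_1,H_2$ then have no common zero in $\mathbb P^2_K$, so they generate an $\mathfrak m$-primary ideal of $A$.

Every other member of $F$ is now a multiple of $\Phi$ or zero. By Lemma 5.1, $G(\lambda)\notin(F(\lambda))$. ∎

## 6. The core lies in the generic reduction

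**Proof of Theorem D.** Let $k$ be the residue field. Put $S=R[Z]_{\mathfrak mR[Z]}$ and $b_i=\sum_jZ_{ij}f_j$, and let $w\in\operatorname{core}(I)$. By Krull's intersection theorem, it suffices to show that $w\in\mathcal Q+\mathfrak m^rS$ for every $r\ge1$.

By Cohen's structure theorem, $\bar R=R/\mathfrak m^r$ is a finite algebra over a local ring $C$ with residue field $k$, where $C$ is a field or a discrete valuation ring. Let $\pi$ generate the maximal ideal of $C$, with $\pi=0$ if $C$ is a field. Consider the finite $C[Z]$-modules
$$M=\bar R[Z]/(b_1,\dots,b_\ell),\qquad M'=M/wM.$$
Both are killed by a power of $\pi$.

The ring $\widetilde C=C[Z]_{\pi C[Z]}$ is a field or a discrete valuation ring. So $M\otimes\widetilde C$ and $M'\otimes\widetilde C$ are finite direct sums of modules $\widetilde C/(\pi^a)$ with $a\ge1$. These decompositions already hold over $C[Z]_g$ for some $g\notin\pi C[Z]$. Therefore, whenever $\lambda\in C^{\ell\times n}$ and $g(\lambda)$ is a unit,
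$$\operatorname{length}_C\,M/(Z-\lambda)M=\operatorname{length}_{\widetilde C}\,M\otimes\widetilde C,$$
and the same equality holds for $M'$.

An $\ell\times n$ coefficient matrix over $R$ gives a reduction of $I$ whenever its residue lies in a certain nonempty Zariski open subset of $k^{\ell\times n}$ [HS2, §8.6]. Since $k$ is infinite, we can choose $\lambda$ with residue in this set and with $g(\lambda)$ a unit. Lift its image in $\bar R$ to $R$, and let $J$ be the resulting reduction. Since $w\in J$,
$$M/(Z-\lambda)M=R/(J+\mathfrak m^r)=M'/(Z-\lambda)M'.$$

Thus $M\otimes\widetilde C$ and its quotient $M'\otimes\widetilde C$ have the same length, so $w=0$ in $M\otimes\widetilde C$. The elements of $C[Z]\setminus\pi C[Z]$ become units in $S/\mathfrak m^rS$. Hence $w\in\mathcal Q+\mathfrak m^rS$. ∎

## References

[BH] W. Bruns and J. Herzog, *Cohen–Macaulay Rings*, revised edition, Cambridge University Press, 1998.

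[BHK] T. Boege, A. Hofer and T. Kahle, Trinomial containment in polynomial ideals is undecidable, arXiv:2608.31162.

[CPU] A. Corso, C. Polini and B. Ulrich, The structure of the core of ideals, *Math. Ann.* 321 (2001), 89–105.

[De] J. Denef, The Diophantine problem for polynomial rings and fields of rational functions, *Trans. Amer. Math. Soc.* 242 (1978), 391–399.

[FMPU] L. Fouli, J. Montaño, C. Polini and B. Ulrich, The core of monomial ideals, *Algebra Number Theory* 19 (2025), no. 8.

[HS1] C. Huneke and I. Swanson, Cores of ideals in 2-dimensional regular local rings, *Michigan Math. J.* 42 (1995), 193–208.

[HS2] C. Huneke and I. Swanson, *Integral Closure of Ideals, Rings, and Modules*, Cambridge University Press, 2006.

[HT] C. Huneke and N. V. Trung, On the core of ideals, *Compos. Math.* 141 (2005), 1–18.

[HyS] E. Hyry and K. E. Smith, On a non-vanishing conjecture of Kawamata and the core of an ideal, *Amer. J. Math.* 125 (2003), 1349–1410.

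[Ma] Yu. Matiyasevich, *Hilbert's Tenth Problem*, MIT Press, 1993.

[Mc] J. McCullough, A family of ideals with few generators in low degree and large projective dimension, *Proc. Amer. Math. Soc.* 139 (2011), 2017–2023.

[OA] OpenAI, Hilbert's tenth problem over the rational numbers, preprint, 2026, github.com/openai/math.

[PU] C. Polini and B. Ulrich, A formula for the core of an ideal, *Math. Ann.* 331 (2005), 487–503.

[RS] D. Rees and J. Sally, General elements and joint reductions, *Michigan Math. J.* 35 (1988), 241–254.

[Si1] J. H. Silverman, *The Arithmetic of Elliptic Curves*, Springer, 1986.

[Si2] J. H. Silverman, *Advanced Topics in the Arithmetic of Elliptic Curves*, Springer, 1994.

[Wi] H. Wiebe, Über homologische Invarianten lokaler Ringe, *Math. Ann.* 179 (1969), 257–274.

[ZS] O. Zariski and P. Samuel, *Commutative Algebra*, Vol. II, Van Nostrand, 1960.
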